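\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\fab}{\mathrm{fab}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{prop}{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[NONSINGULAR EQUATIONS AND FINITE QUOTIENTS]{NONSINGULAR EQUATIONS AND FINITE QUOTIENTS OF FREE AND SURFACE GROUPS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} A system of $n$ equations in $n$ unknowns over a group is called nonsingular if its matrix of exponent
sums has non-zero determinant. We prove that such a system over a free group or an orientable surface group
has a solution whenever it has one in every finite solvable quotient.
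\end{abstract}

\keywords{Equations over Groups, Local-Global Principle, Profinite Topology, Novikov Rings}
\subjclass[2020]{Primary 20F70, Secondary 20E05, 20E26.}

\maketitle

\section{Introduction}
Let $G$ be a group and let $F_n$ be the free group on $x_1,\dots,x_n$. A {\it system of equations} over $G$ in $n$ unknowns
is a subset $\Sigma \subseteq G*F_n$. A {\it solution} is a tuple from $G^n$ whose substitution for $(x_1,\dots,x_n)$ makes
every element of $\Sigma$ trivial. Any homomorphism $G \to Q$ turns $\Sigma$ into a system over $Q$ and takes solutions to
solutions. One says that the {\it local-global principle} holds for $\Sigma$ if the existence of a solution in
every finite quotient of $G$ implies the existence of a solution in $G$.

The {\it exponent matrix} of $\Sigma$ has a row for each $w \in \Sigma$, listing the exponent sums of
$x_1,\dots,x_n$ in $w$. A system of $n$ equations in $n$ unknowns is {\it nonsingular} if the determinant of this matrix
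is non-zero. These systems have been central to the theory of equations over groups since
Gerstenhaber and Rothaus \cite{G-R} showed that a nonsingular system over a finite group can be solved in a larger
finite group.

Over a free group the local-global principle is known for several particular equations. For $x^{-1}ax=b$ it is
conjugacy separability \cite{Stebe}. Lubotzky proved it for $x^m=a$ (see \cite{Thompson}), and Khelif \cite{Khelif}
for $[x,y]=a$. Ghosh, Meiri and Sarnak \cite{G-M-S} extended the last result to $\mathrm{SL}_2(\Z)$.

In 1999 Coulbois and Khelif \cite{C-K} found an equation over a free group for which the principle fails. This left
the problem of determining for which classes of systems it does hold. We settle this problem for nonsingular systems,
with any number of unknowns and no restriction on the shape of the equations. As far as we know, this case was open.

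By a {\it surface group} we mean the fundamental group of a closed connected surface other than the three non-orientable
surfaces of Euler characteristic at least $-1$. Let $\C$ be the smallest class of groups which contains the finitely
generated free groups and the surface groups, and contains $G_1*G_2$ and $G_1\times G_2$ whenever it contains $G_1$
and $G_2$. Our main result is

\begin{thm} \label{main} Let $G$ be a finitely generated free group, a surface group or, more generally, any group from $\C$.
Let $\Sigma$ be a system of equations over $G$ in $n$ unknowns whose exponent matrix has rank $n$. If $\Sigma$ has a
solution in every finite solvable quotient of $G$, then it has a solution in $G$.
\end{thm}

In particular, if $w_1,\dots,w_n \in G*F_n$ form a nonsingular system, then the image of the map
$(w_1,\dots,w_n):G^n \to G^n$ is closed in the profinite topology. Lubotzky's theorem is the case of the word $x^m$.

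By \cite{C-K}, the assumption on the rank cannot be omitted, and we make no claim about systems of smaller rank. Nor can
``solvable'' be replaced with ``nilpotent''. The equation $x^2ax^{-1}a^{-1}=b$ over the free group on $a,b$ has exponent sum $1$,
so it can be solved in every nilpotent quotient by lifting along a central series. But it has no solution in $S_3$ if $a$ is sent
to a transposition and $b$ to a $3$-cycle: $x$ would have to be even, and then the left-hand side equals $x^3=1$.

The theorem can also be stated without equations.

\begin{cor} \label{retract} Let $\iota:G \to \Gamma$ be a homomorphism from a group $G \in \C$ to a finitely generated group,
such that $H_1(G;\Q) \to H_1(\Gamma;\Q)$ is onto. If every homomorphism from $G$ to a finite solvable group factors
through $\iota$, then $\iota$ has a left inverse.
\end{cor}

To see this, extend $\iota$ to an epimorphism $G*F_n \to \Gamma$ and apply Theorem \ref{main} to its kernel $\Sigma$. The exponent
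matrix presents the cokernel of $H_1(G;\Z) \to H_1(\Gamma;\Z)$, so it has rank $n$.

The closest earlier results concern Grothendieck pairs. Jaikin-Zapirain \cite{Jaikin} proved that a homomorphism from a
finitely generated free group to a finitely generated residually finite group is an isomorphism if it induces an isomorphism
of profinite completions, and he proved the prosolvable analogue as well. For surface groups and further examples see
Jaikin-Zapirain and Lubotzky \cite{J-L}. These statements about free and surface groups follow from Corollary \ref{retract}.
In the corollary, however, the completion of $G$ need only be a retract of the completion of $\Gamma$, which may be much
larger. This is the situation that arises from a system of equations.

The proof of Theorem \ref{main} turns $\Sigma$ into a linear system over the group ring of an auxiliary group, which is
shown to be RFRS (this property also plays a part in \cite{Jaikin}). After passing to a subgroup of finite index, a theorem of
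Kielak \cite{Kielak} allows us to solve the linear system by two infinite series running in opposite directions. The finite
quotients force the two series to coincide, and so both are finite.

Here is a topological application. A link in $S^3$ is a {\it boundary link} if its components bound pairwise disjoint
Seifert surfaces.

\begin{prop} For an $m$-component link in $S^3$ with group $\pi$, the following conditions are equivalent.
\begin{itemize}
\item[1)] The link is a boundary link.
\item[2)] One can choose meridians $\mu_1,\dots,\mu_m \in \pi$, one for each component, so that every map from
$\{\mu_1,\dots,\mu_m\}$ to a finite solvable group extends to a homomorphism of $\pi$.
\end{itemize}
\end{prop}

\begin{proof} A choice of meridians defines a homomorphism $\iota:F_m \to \pi$ which is an isomorphism on first homology.
By the criterion of Smythe and Guti\'errez \cite{Gut}, condition 1) holds if and only if $\iota$ has a left inverse for some choice
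of meridians. By Corollary \ref{retract}, this is equivalent to 2).
\end{proof}

Our argument uses actions on trees with cyclic edge stabilizers, and it does not answer the following

\vspace{.3cm}
\noindent {\bf Question.} Does Theorem \ref{main} hold for all limit groups, or for all right-angled Artin groups?

\vspace{.3cm}
The linear part of the argument needs no tree. It gives a local-global principle for linear systems over the integral group
ring of any finitely generated virtually RFRS group (Corollary \ref{linear}).

\section{Auxiliary results}

For a system $\Sigma$ over $G$, let $G_\Sigma$ be the quotient of $G*F_n$ by the normal closure of $\Sigma$. Given a
homomorphism $G \to Q$, the solutions of $\Sigma$ in $Q$ correspond to its extensions $G_\Sigma \to Q$.
If $\Sigma=\{w_1,\dots,w_n\}$, we write $\det \Sigma$ for the determinant of the exponent matrix.

\begin{rem} \label{unique} If a prime $p$ does not divide $\det\Sigma$, then a homomorphism from $G$ to a finite $p$-group $Q$
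has at most one extension to $G_\Sigma$.
\end{rem}

Indeed, let $Z \le Q$ be a central subgroup of order $p$. By induction on $|Q|$, two solutions agree modulo $Z$. They therefore differ
by an element of $Z^n\cong \F_p^n$ which is annihilated by the exponent matrix, and this element must be trivial.

The {\it Jacobian} of $\Sigma=\{w_1,\dots,w_n\}$ is the matrix of Fox derivatives
$J=(\partial w_s/\partial x_k) \in M_n(\Z G_\Sigma)$, where the elements of $G$ are treated as constants. The augmentation
takes $J$ to the exponent matrix.

Let $W$ be a left $\Z G_\Sigma$-module and let $\delta:G \to W$ be a derivation, that is,
$\delta(gh)=\delta(g)+g\delta(h)$. For every column $y \in W^n$ there is a unique derivation $\delta_y:G*F_n \to W$ which
extends $\delta$ and sends $x_k$ to $y_k$. It satisfies $\delta_y(w_s)=\delta_0(w_s)+\sum_k J_{sk}y_k$. Hence $\delta_y$ descends to
$G_\Sigma$ if and only if
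\begin{equation} \label{fox} Jy=b(\delta), \quad \mbox{where } b(\delta)=-\bigl(\delta_0(w_s)\bigr)_{s=1}^n \in W^n. \end{equation}
For a homomorphism of modules $\phi:W \to W'$ we have $b(\phi\circ\delta)=\phi(b(\delta))$.

For a finitely generated group $G$, let $G^{\fab}$ be the quotient of $H_1(G;\Z)$ by its torsion subgroup. We write this group
multiplicatively. Given a prime $p$, put $N_0(G)=G$ and
$$N_{i+1}(G)=\ker\Bigl(N_i(G) \to N_i(G)^{\fab}/(N_i(G)^{\fab})^p\Bigr).$$
These are normal subgroups of $p$-power index in $G$, and $N_i(N_j(G))=N_{i+j}(G)$. By induction, every homomorphism $G \to G'$ maps $N_i(G)$ into
$N_i(G')$. Following Koberda and Suciu \cite{K-S}, we say that $G$ is RFR$p$ if $\bigcap_i N_i(G)=\{1\}$. The next
statement is essentially contained in their paper.

\begin{lemma} \label{rfrp} Every group from $\C$ is RFR$p$ for every prime $p$. \end{lemma}

\begin{proof} In a free group $N_{i+1}=N_i^p[N_i,N_i]$, and the claim holds because free groups are residually finite $p$-groups.
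By functoriality, a finitely generated group which is residually RFR$p$ is itself RFR$p$. This deals with direct products and with
surface groups, which are residually free \cite{GBaum}, \cite{BBaum}.

Suppose that $G_1,G_2$ are RFR$p$ and $1 \neq g \in G=G_1*G_2$. For large $i$ the element $g$ survives in $Q_1*Q_2$, where
$Q_k=G_k/N_i(G_k)$. The group $N_i(G)$ maps into the kernel $\Phi$ of $Q_1*Q_2 \to Q_1\times Q_2$, which is a finitely
generated free group. Hence $N_{i+l}(G)$ maps into $N_l(\Phi)$, and $g \notin N_{i+l}(G)$ for large $l$.
\end{proof}

A finitely generated group $L$ is called RFRS \cite{Agol} if it has a {\it witnessing chain}. This is a chain
$L=L_0 \ge L_1 \ge \dots$ of normal subgroups of finite index, with trivial intersection, such that
$$K_i \stackrel{def}{=} \ker(L_i \to L_i^{\fab}) \le L_{i+1} \quad \mbox{for all } i.$$
The subgroups $K_i$ are normal in $L$, and they too form a descending chain with trivial intersection.

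Let $H$ be a group and let $\chi:H \to \Z$ be a non-zero homomorphism. The {\it Novikov rings} $\Lambda^+(H,\chi)$ and
$\Lambda^-(H,\chi)$ are defined as follows: $\Lambda^\pm(H,\chi)$ consists of the formal sums $\sum_{h\in H} c_hh$, $c_h \in \Q$, whose
support has finite intersection with $\{h~|~\pm\chi(h) \le r\}$ for every $r \in \Z$. A square matrix over $\Z H$ will be called
{\it $\chi$-invertible} if it is invertible over both of these rings.

Suppose that $H$ has finite index in $L$ and $L=t_1H\sqcup\dots\sqcup t_dH$. For $J \in M_n(\Z L)$ define $J^H \in M_{nd}(\Z H)$ by replacing each
$g \in L$ with the $d\times d$ matrix whose $(k,l)$-entry is $t_k^{-1}gt_l$ if this element lies in $H$, and $0$ otherwise. Then $J^H$
is the matrix of left multiplication by $J$ on the right $\Z H$-module of columns $(\Z L)^n$. It is also the matrix of right
multiplication by $J$ on the left $\Z H$-module of rows. We say that $J$ is {\it $\ell^2$-injective} if it has trivial kernel on
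$\ell^2(L)^n$.

\begin{lemma} \label{kielak} {\normalfont (Kielak \cite[Thm. 5.2]{Kielak})} Let $L$ be a non-trivial finitely generated RFRS group
with a witnessing chain $(L_i)$, and let $J \in M_n(\Z L)$ be $\ell^2$-injective. Then there are $j \ge 0$ and a non-zero
homomorphism $\chi:L_j \to \Z$ such that $J^{L_j}$ is $\chi$-invertible.
\end{lemma}

This is the cited theorem for the complex $(\Q L)^n \stackrel{J}{\to} (\Q L)^n$, whose $\ell^2$-Betti numbers vanish. The
theorem gives a subgroup $H$ of finite index and a non-empty open set $U=-U \subseteq H^1(H;\R)$ such that the complex is
acyclic over the Novikov ring of each character from $U$. The subgroup produced by its proof is a term of the witnessing chain.
We take for $\chi$ a positive multiple of a non-zero rational point of $U$. Another proof is given in \cite[Thm. 7.1]{O-S}.

The next lemma is a standard consequence of commutative algebra.

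\begin{lemma} \label{virtab} Let $B$ be a group with a finitely generated free abelian normal subgroup $A$ of finite index, and let
$W$ be a finitely generated left $\Z B$-module. For $m \ge 1$ consider the finite $\Z[B/A^m]$-module
$$W_m=W\Big/\Bigl(mW+\sum_{a \in A}(a^m-1)W\Bigr).$$
Let $J \in M_n(\Z B)$ and $b \in W^n$. If $Jy=b$ has a solution in $W_m^n$ for every $m$, then it has a solution in $W^n$.
\end{lemma}

\begin{proof} Let $R \subseteq \Z A$ be the ring of invariants of the finite group $B/A$. It is central in $\Z B$. By Noether's
theorem, $R$ is a finitely generated ring and $\Z A$ is a finitely generated $R$-module. Thus $Y=W^n/JW^n$ is a finitely generated
$R$-module.

Suppose that the class $\bar b\in Y$ is non-zero, and choose a maximal ideal $\mathfrak m$ of $R$ containing its annihilator. By Krull's
intersection theorem, $\bar b \notin IY$ for some power $I$ of $\mathfrak m$. The field $R/\mathfrak m$ is finitely generated as a ring, so it
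is finite, and therefore $R/I$ is finite. Hence $W/IW$ is a finite $\Z B$-module, and it is a quotient of some $W_m$. A solution in
$W_m^n$ now gives $b \in JW^n+IW^n$, which is a contradiction.
\end{proof}

For a set $X$, let $\Z[X]$ be the free abelian group with basis $X$. The following lemma is the main step of our argument.

\begin{lemma} \label{two} Let $\chi:H \to \Z$ be a non-zero homomorphism and let $J \in M_n(\Z H)$ be $\chi$-invertible. Let $X$ be
an $H$-set all of whose point stabilizers lie in $\ker\chi$.
\begin{itemize}
\item[(a)] $J$ is injective on $\Z[X]^n$.
\item[(b)] Let $K_0 \ge K_1 \ge \dots$ be normal subgroups of $H$ contained in $\ker \chi$, such that any two distinct points of $X$
lie in distinct $K_i$-orbits for some $i$. Let $b \in \Z[X]^n$. If $Jy=b$ has a solution in $\Z[K_i\backslash X]^n$ for every $i$,
then it has a solution in $\Z[X]^n$.
\end{itemize}
\end{lemma}

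\begin{proof} By the assumption on stabilizers, there is a function $\eta:X \to \Z$ with $\eta(hx)=\chi(h)+\eta(x)$. Let $M^\pm(X)$ be
the space of functions $X \to \Q$ whose support has finite intersection with $\{x~|~\pm\eta(x)\le r\}$ for every $r$. Convolution makes
$M^\pm(X)$ a module over $\Lambda^\pm(H,\chi)$, so $J$ acts bijectively on $M^\pm(X)^n$. Since $\Z[X] \subseteq M^\pm(X)$, this proves
(a).

For (b), let $y^\pm \in M^\pm(X)^n$ be the solutions of $Jy^\pm=b$, and let $y^{(i)}$ be a solution in $\Z[K_i\backslash X]^n$.
The function $\eta$ descends to $K_i \backslash X$, and summation over $K_i$-orbits defines homomorphisms of
$\Lambda^\pm(H,\chi)$-modules
$$q_i:M^\pm(X) \to M^\pm(K_i\backslash X).$$
These sums are finite because $\eta$ is constant on each orbit. The element $y^{(i)}$ belongs to both of the modules
$M^\pm(K_i\backslash X)^n$, and $J$ is injective on each of them. Therefore
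\begin{equation} \label{agree} q_i(y^+)=y^{(i)}=q_i(y^-) \quad \mbox{for all } i. \end{equation}

Regard $y^+$ and $y^-$ as functions $X \to \Q^n$. Fix $r \in \Z$, and let $X_r$ be the set of points $x$ with $\eta(x)=r$ at which at
least one of them is non-zero. This set is finite, so it injects into $K_i\backslash X$ for large $i$. For such $i$, formula
(\ref{agree}) gives
$$y^+(x)=y^{(i)}(K_ix)=y^-(x) \quad \mbox{for all } x \in X_r.$$
As $r$ was arbitrary, $y^+=y^-$, and this function takes values in $\Z^n$. Its support has finite intersection with both
$\{\eta \le 0\}$ and $\{\eta \ge 0\}$. Hence it lies in $\Z[X]^n$.
\end{proof}

\begin{cor} \label{linear} Let $H$ be a finitely generated virtually RFRS group, let $J \in M_n(\Z H)$ be $\ell^2$-injective, and let
$b \in (\Z H)^n$. If $Jy=b$ has a solution over $(\Z/m\Z)[Q]$ for every $m\ge 1$ and every finite quotient $Q$ of $H$, then it has a
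solution over $\Z H$.
\end{cor}

\begin{proof} If $H' \le H$ has finite index, the system can be rewritten over $\Z H'$, with matrix $J^{H'}$. The hypotheses are
preserved, since every finite index subgroup of $H'$ contains a finite index normal subgroup of $H$. So we may assume that $H$ is RFRS.
If $H$ is trivial, Lemma \ref{virtab} applies. Otherwise, by Lemma \ref{kielak}, we may also assume that $J$ is $\chi$-invertible for some
$\chi:H \to \Z$. Let $K_i$ be the subgroups attached to a witnessing chain of $H$. Lemma \ref{virtab} gives a solution over each
$\Z[H/K_i]$, and Lemma \ref{two}(b), with $X=H$, gives a solution over $\Z H$.
\end{proof}

Thus, for such $H$ and every $\ell^2$-injective $f \in \Z H$, the module $\Z H/f\Z H$ is residually finite. By Pontryagin duality,
periodic points are dense in the corresponding principal algebraic action. For residually finite $H$ this was known when $f$ is
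invertible in the full group $C^*$-algebra \cite{K-N}.

We now return to equations. Fix a prime $p$. A {\it $p$-triple} $(G,\Sigma,\rho)$ consists of
\begin{itemize}
\item a finitely generated RFR$p$ group $G$;
\item a system $\Sigma$ of $n$ equations in $n$ unknowns over $G$, with $p \nmid \det\Sigma$;
\item a homomorphism $\rho:G_\Sigma \to P$ extending the canonical map $G \to P$, where $P$ is the prosolvable completion of $G$
(the inverse limit of its finite solvable quotients).
\end{itemize}

Given a $p$-triple, write $\Gamma=G_\Sigma$ and $N_i=N_i(G)$. Let $\Gamma_i$ be the kernel of the composition
$\Gamma \stackrel{\rho}{\to} P \to G/N_i$. Define
$$L=\Gamma\Big/\bigcap_{i} \Gamma_i,$$
let $L_i$ be the image of $\Gamma_i$ in $L$, and put $K_i=\ker(L_i \to L_i^{\fab})$. Since $\bigcap_i N_i=\{1\}$, the group $G$ embeds in
$\Gamma$ and in $L$. We have $\Gamma=G\Gamma_i$ and $G \cap \Gamma_i=N_i$, and likewise $L=GL_i$ and $G\cap L_i=N_i$.

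We will regard the Jacobian $J$ of $\Sigma$ as a matrix over $\Z L$. As $L/L_i$ is a finite $p$-group, the augmentation ideal of
$\F_p[L/L_i]$ is nilpotent. Since $p \nmid \det \Sigma$, it follows that
\begin{equation} \label{modp} J \mbox{ is invertible over } \F_p[L/L_i] \mbox{ for every } i. \end{equation}

\begin{lemma} \label{cover} Let $(G,\Sigma,\rho)$ be a $p$-triple and let $j \ge 0$. There is a system $\Sigma_j$ over $N_j$ such that
$\Gamma_j=(N_j)_{\Sigma_j}$ and $(N_j,\Sigma_j,\rho|_{\Gamma_j})$ is a $p$-triple. For this triple the roles of $L$ and $L_i$ are
played by $L_j$ and $L_{j+i}$. Its Jacobian is obtained from $J^{L_j}$ by multiplying on both sides by invertible matrices over $\Z L_j$.
\end{lemma}

\begin{proof} Let $Y$ be a presentation complex of $G$. Attach $n$ loops to $Y$, and then $n$ two-cells along the words of $\Sigma$, to obtain
a complex $Z$ with $\pi_1(Z)=\Gamma$. Let $Z_j \to Z$ be the covering corresponding to $\Gamma_j$, of degree $d=|G:N_j|$. The preimage
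$Y_j$ of $Y$ is connected because $\Gamma=G\Gamma_j$, and $\pi_1(Y_j)=N_j$. Outside $Y_j$ there are $nd$ one-cells and $nd$
two-cells. After a maximal tree of $Y_j$ is collapsed, these cells define a system $\Sigma_j$ of $nd$ equations in $nd$ unknowns with
$\Gamma_j=(N_j)_{\Sigma_j}$.

Let $\tilde Z \to Z$ be the regular covering with deck group $L$, and let $\tilde Y$ be the preimage of $Y$. The cellular boundary map
$C_2(\tilde Z,\tilde Y) \to C_1(\tilde Z,\tilde Y)$ is right multiplication by $J$ on $(\Z L)^n$. As a map of free $\Z L_j$-modules, it
is given by $J^{L_j}$ in one pair of bases and by the Jacobian of $\Sigma_j$ in another. The exponent matrix of $\Sigma_j$ represents the
boundary map of the pair $(Z_j,Y_j)$, which is multiplication by $J$ on $\Z[L/L_j]^n$. Hence $p \nmid \det\Sigma_j$ by (\ref{modp}).

If a normal subgroup of $N_j$ has finite solvable quotient, then its core in $G$ has finite solvable quotient in $G$. So the kernel of
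$P \to G/N_j$ is the prosolvable completion of $N_j$. The remaining assertions follow from $N_i(N_j)=N_{j+i}$.
\end{proof}

\begin{lemma} \label{integral} Let $(G,\Sigma,\rho)$ be a $p$-triple.
\begin{itemize}
\item[(a)] The group $L$ is RFRS with witnessing chain $(L_i)$, and $J\in M_n(\Z L)$ is $\ell^2$-injective.
\item[(b)] For all $i\ge 0$ and $m\ge 1$ the group $Q_{i,m}=L/K_iL_i^m$ is finite and solvable. The projection $\Gamma \to Q_{i,m}$
is the composition of $\rho$ with the continuous extension $P \to Q_{i,m}$ of the natural map $G \to Q_{i,m}$.
\end{itemize}
\end{lemma}

\begin{proof} Fix $i$, and put $A=N_i^{\fab}$ and $B=G/\ker(N_i \to A)$. Then $A$ is a free abelian normal subgroup of $B$ and $B/A=G/N_i$.
The groups $B/A^m$ are finite solvable quotients of $G$. Hence $\rho$ induces a homomorphism
$$\sigma:\Gamma \to \hat B=\varprojlim_m B/A^m$$
which extends $G \to B \subseteq \hat B$. We claim that $\sigma(\Gamma)=B$.

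The subgroup $\sigma(\Gamma_i)$ lies in the abelian group $\hat A=A \otimes \hat\Z$ and contains $\sigma(N_i)=A$. By Lemma \ref{cover}, the
map $H_1(N_i;\Z) \to H_1(\Gamma_i;\Z)$ has finite cokernel, so $\sigma(\Gamma_i)/A$ is finite. But $\hat\Z/\Z$ is torsion-free, and so is
$\hat A/A$. Therefore $\sigma(\Gamma_i)=A$, and the claim follows from $\Gamma=G\Gamma_i$.

The image of $N_{i+l}$ in $A$ lies in $N_l(A)=A^{p^l}$. Thus $B/A^{p^l}$ is a quotient of $G/N_{i+l}$, and
$\sigma(\Gamma_{i+l}) \le A^{p^l}$ for every $l$. Consequently $\sigma$ factors through an epimorphism $L \to B$, under which $L_i$ is the
full preimage of $A$. The first Betti numbers satisfy
$$b_1(L_i) \le b_1(\Gamma_i) \le b_1(N_i)=\operatorname{rank} A,$$
so the induced epimorphism $L_i^{\fab} \to A$ is an isomorphism. Hence $\sigma$ identifies $L/K_i$ with $B$, and $Q_{i,m}$ with $B/A^m$.
Part (b) now follows from the definition of $\sigma$.

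Since $B/A^p=G/N_{i+1}$, we also obtain $K_i \le L_{i+1}$. So $(L_i)$ is a witnessing chain. By (\ref{modp}), $J$ has trivial kernel on
$\Q[L/L_i]^n$ for every $i$. L\"uck's approximation theorem \cite{Luck} states that the dimensions of these kernels, divided by $|L:L_i|$,
converge to the von Neumann dimension of the kernel on $\ell^2(L)^n$. Thus $J$ is $\ell^2$-injective.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof} We argue by induction on the number of free and direct products used to build $G$. A system over $G_1 \times G_2$ has a solution if and only if
both of its projections do, and the projections satisfy the hypotheses of the theorem. So we may suppose that $G$ is non-trivial and is
a free group, a surface group, or a free product $G_1*G_2$ of groups from $\C$ for which the theorem holds.

Choose a nonsingular subsystem $\Sigma' \subseteq \Sigma$ of $n$ equations and a prime $p \nmid \det\Sigma'$. By Lemma \ref{rfrp}, $G$ is
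RFR$p$. Suppose that $u\in G^n$ is a solution of $\Sigma'$. By Remark \ref{unique}, its image in any finite $p$-quotient of $G$ coincides with
the solution of $\Sigma$ which exists there. As $G$ is residually a finite $p$-group, $u$ is a solution of $\Sigma$. We may therefore assume that
$\Sigma=\Sigma'$.

The sets of solutions of $\Sigma$ in the finite solvable quotients of $G$ form an inverse system of non-empty finite sets. A point of its
inverse limit defines a homomorphism $\rho$ such that $(G,\Sigma,\rho)$ is a $p$-triple. We use the notation
$\Gamma,\Gamma_i,N_i,L,L_i,K_i,J$ from Section 2. The images of $x_1,\dots,x_n$ solve $\Sigma$ in $L$, so it suffices to prove that $L=G$.

By Lemmas \ref{integral}(a) and \ref{kielak}, there are $j \ge 0$ and a non-zero homomorphism $\chi:L_j \to \Z$ such that $J^{L_j}$ is
$\chi$-invertible. We will find an action of $N_j$ on a tree $T$ with the following properties.
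\begin{itemize}
\item[\bf (T1)] The action preserves an orientation of the edges and has finitely many orbits of edges.
\item[\bf (T2)] Every edge stabilizer is cyclic (possibly trivial) and lies in $\ker\chi$.
\item[\bf (T3)] Every vertex stabilizer $S$ either lies in $\ker\chi$ or satisfies $S=\bigcap_{i \ge j} L_iS$.
\end{itemize}

{\bf CASE 1.} $G$ is free.

Then $N_j$ is a finitely generated free group, and we take its Cayley tree.

{\bf CASE 2.} $G$ is a surface group.

Then $N_j=\pi_1(M)$ for a closed surface $M$. Represent $\chi|_{N_j}$ by a smooth map from $M$ to the circle. The preimage of a regular value is a
finite union of disjoint co-oriented simple closed curves. Let $T$ be the tree dual to the preimage of these curves in the universal cover of
$M$. Up to conjugacy, an edge stabilizer is the image of the fundamental group of one of the curves, and a vertex stabilizer is the image of the
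fundamental group of a complementary region. Each curve and each region is mapped to a proper subset of the circle. Hence all the stabilizers lie
in $\ker\chi$, and (T1)--(T3) hold.

{\bf CASE 3.} $G=G_1*G_2$, and the theorem holds for $G_1$ and $G_2$.

Let $T$ be the Bass--Serre tree of the free product. Properties (T1) and (T2) are clear. The vertex stabilizers in $N_j$ are the groups
$L_j \cap gG_kg^{-1}$, where $g \in G$ and $k=1,2$. By symmetry, (T3) will follow once we show that
\begin{equation} \label{closed} \bigcap_i L_iG_1=G_1. \end{equation}

Let $r:G \to G_1$ be the retraction which kills $G_2$. The system $r(\Sigma)$ has a solution in every finite solvable quotient of $G_1$, and so, by
induction, in $G_1$. Thus $r$ extends to a homomorphism $r':\Gamma \to G_1$. Since $r(N_i) \le N_i$, the map $r$ induces an endomorphism $\bar r$ of
$G/N_i$. The two compositions
$$\Gamma \stackrel{r'}{\longrightarrow} G_1 \longrightarrow G/N_i \quad \mbox{and} \quad
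\Gamma \longrightarrow \Gamma/\Gamma_i=G/N_i \stackrel{\bar r}{\longrightarrow} G/N_i$$
agree on $G$, so they are equal by Remark \ref{unique}. Hence $r'(\Gamma_i) \le N_i \le \Gamma_i$.

Suppose that $\gamma \in \Gamma$ can be written, for every $i$, as $\gamma=\gamma_ig_i$ with $\gamma_i \in \Gamma_i$ and $g_i \in G_1$. Then
$\gamma\, r'(\gamma)^{-1}=\gamma_i\, r'(\gamma_i)^{-1} \in \Gamma_i$ for all $i$. So the image of $\gamma$ in $L$ equals $r'(\gamma) \in G_1$,
and (\ref{closed}) is proved.

\vspace{.2cm}
The rest of the argument is the same in all three cases. Since $L=GL_j$, it is enough to show that $L_j=N_j$. Replace our triple with the triple
$(N_j,\Sigma_j,\rho|_{\Gamma_j})$ of Lemma \ref{cover}, and keep the old letters for the new objects, including $n$. In other words, we may assume that
$j=0$. Now $\chi$ is defined on $L$, the Jacobian $J$ is $\chi$-invertible, and $G$ acts on a tree $T$ with properties (T1)--(T3).

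Consider the induced modules
$$E=\Z L\otimes_{\Z G}C_1(T;\Z), \qquad V=\Z L\otimes_{\Z G}C_0(T;\Z),$$
and the induced boundary map $\partial:E \to V$. We have $E=\Z[X]$, where $X$ is a finite disjoint union of coset spaces $L/C$, with $C$ an edge
stabilizer. Similarly, $V$ is a direct sum of modules $\Z[L/S]$, with $S$ a vertex stabilizer. Fix a vertex $v$ of $T$ and identify it with
$1 \otimes v\in V$. For $g \in G$ let $\delta(g) \in E$ be the $1$-chain of the geodesic from $v$ to $gv$. Then $\delta:G \to E$ is a
derivation and $\partial\delta(g)=gv-v$. Put $b=b(\delta) \in E^n$. We claim that
\begin{equation} \label{solve} Jy=b \quad \mbox{for some } y \in E^n. \end{equation}

Fix $i$, and regard $W=\Z[K_i\backslash X]$ as a finitely generated module over the group $B=L/K_i$. This group has the free abelian normal
subgroup $A=L_i/K_i$ of finite index, and $B/A^m=Q_{i,m}$. Let $W_m$ be the finite module from Lemma \ref{virtab}, and let $\bar\delta:G \to W_m$ be
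the derivation induced by $\delta$. The formula $\theta(g)=(\bar\delta(g),\bar g)$ defines a homomorphism
$$\theta:G \to W_m \rtimes Q_{i,m}$$
to a finite solvable group. Extend $\theta$ continuously to $P$ and compose it with $\rho$. By Lemma \ref{integral}(b), the second coordinate of the
resulting homomorphism $\Gamma \to W_m \rtimes Q_{i,m}$ is the natural projection. Its first coordinate is therefore a derivation $\Gamma \to W_m$,
for the given action of $\Gamma$, which extends $\bar\delta$. By (\ref{fox}), the system $Jy=b$ has a solution in $W_m^n$. This holds for all $m$, so
Lemma \ref{virtab} provides a solution in $\Z[K_i\backslash X]^n$.

Next we check the hypotheses of Lemma \ref{two}(b). The subgroups $K_i$ lie in $K_0 \le \ker\chi$, and the point stabilizers of $X$ lie in $\ker\chi$
by (T2). Since the $K_i$ are normal, it remains to verify that $\bigcap_i K_iC=C$ for each edge stabilizer $C=\langle c \rangle$. This is clear if
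$c=1$. Otherwise let $l$ be the largest index with $c \in L_l$. Then $c \notin K_l$, so $c$ has infinite order in the free abelian group $L_l/K_l$.
If $h \in K_ic^{m_i}$ for all $i \ge l$, then reduction modulo $K_l$ shows that $m_i=m_l$. Hence $hc^{-m_l} \in \bigcap_i K_i=\{1\}$, as required.
Now (\ref{solve}) follows from Lemma \ref{two}(b).

We also claim that $J$ is injective on $V^n$. It suffices to consider a summand $\Z[L/S]^n$. If $S \le \ker\chi$, this is Lemma \ref{two}(a).
Otherwise, by (T3), any non-zero element of $\Z[L/S]^n$ has non-zero image in $\Z[L/L_iS]^n$ for large $i$. On this finitely generated free abelian
group $J$ is injective, because it is invertible modulo $p$ by (\ref{modp}).

Finally, the derivation $\gamma \mapsto \gamma v-v$ from $\Gamma$ to $V$ extends $\partial\circ\delta$. So, by (\ref{fox}), the column
$z=(x_kv-v)_{k=1}^n$ satisfies $Jz=\partial b$. By (\ref{solve}) we also have $J(\partial y)=\partial b$. Since $J$ is injective on $V^n$,
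$$x_kv-v=\partial y_k \quad \mbox{for } k=1,\dots,n.$$
Consider the homomorphism $V \to \Z[L/G]$ which sends $h \otimes u$ to $hG$ for every $h \in L$ and every vertex $u$ of $T$. It vanishes on
$\partial E$. Applying it to the last equality, we get $x_kG=G$ in $L/G$ for all $k$. The group $L$ is generated by $G$ and the images of
$x_1,\dots,x_n$. Therefore $L=G$, and the theorem is proved.
\end{proof}

\end{document}
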